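# Local-to-global rigidity at parabolic and Cremer points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every local analytic conjugacy between two rational maps at a parabolic or Cremer fixed point is algebraic, and comes from a rational map of which both are factors. For parabolic points of polynomials this was conjectured by Inou and Mukherjee. At a parabolic point, a single one of the Birkhoff–Écalle–Voronin transition maps determines the degree of the rational map, and determines the map up to boundedly many possibilities. We deduce that every non-linearizable germ $e^{2\pi i\alpha}z+z^2$ has trivial centralizer. Finally, every analytic relation that holds at infinitely many times between parabolic orbits of rational maps is a consequence of algebraic relations.

## 1. Introduction

A *rational map* has degree at least 2, and a *rational function* is any nonconstant one. We write $f^n$ for iterates and $(f,p)$ for the germ of $f$ at a fixed point $p$. Conjugacies of germs are holomorphic.

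We call $p$ *non-linearizable* if it is indifferent ($|f'(p)|=1$) and the germ is not conjugate to a rotation. Equivalently, $p$ is indifferent and lies in the Julia set $J(f)$ [Mi, §11]. These are the parabolic and Cremer points. We call $f$ a *factor* of a rational map $G$ if $P\circ G=f\circ P$ for a rational function $P$. This forces $\deg f=\deg G$.

### Previous results

A germ $z+az^{k+1}+\cdots$, $a\neq0$, has $k$ attracting petals. By Birkhoff, Écalle and Voronin, it is classified by its formal invariants and $2k$ transition maps between Fatou coordinates, the *horn maps*. These can be prescribed independently of one another (see [IY]). Klimeš, Mardešić, Radunović and Resman [KMRR] asked how to read a map from one of its orbits, and showed how to read all the transition maps from a theta function of the orbit.

We ask how much these local invariants know about the global map that produced the orbit. The best results known to us are the following.

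* Lomonaco–Mukherjee [LM] and Inou–Mukherjee [IM] proved that the parabolic germ determines the map within the unicritical families $z^d+c$. In the introduction of [IM] it is conjectured that two polynomial parabolic germs can be conjugate only if the polynomials are polynomial semiconjugates of a common polynomial.
* Inou [In] proved that conjugacies between polynomial-like restrictions of rational maps are algebraic. Related theorems are due to Buff–Epstein [BE], Dujardin–Favre–Gauthier [DFG] and Ji–Xie [JX]. They start from more than a conjugacy of germs at one indifferent point.
* Cremer germs have no known analytic classification, and their centralizers can be uncountable [PM]. Avila, Cheraghi and Eliad [ACE] gave the first examples with trivial centralizer. They proved triviality for $e^{2\pi i\alpha}z+z^2$ for a dense set of irrational $\alpha$, as well as for all rational $\alpha$.

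### New results

**Theorem A.** *Let $p,q$ be non-linearizable fixed points of rational maps $f,g$, and let $\varphi$ conjugate $(f,p)$ to $(g,q)$. Then there are a rational map $G$ with a fixed point $o$, and rational functions $P,Q$ that are locally injective at $o$ and send it to $p,q$, such that*
$$P\circ G=f\circ P,\qquad Q\circ G=g\circ Q,\qquad \varphi=Q\circ P^{-1}.$$
*In particular, $\varphi$ is algebraic and $\deg f=\deg g$. If $f,g$ are polynomials, then $G,P,Q$ can be chosen to be polynomials.*

*Moreover, $(f,p)$ is not conjugate to a germ of any transcendental entire function.*

This proves the Inou–Mukherjee conjecture and extends it to rational maps and to Cremer points. One cannot expect Möbius conjugacy in general: if $f=A\circ B$, then $B$ conjugates $(f,p)$ to a germ of $B\circ A$.

Two germs of multiplier 1 *share a horn map* if one horn map of the first equals one horn map of the second, up to translations in the source and target (see §4).

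**Theorem B.** *If germs $(f,p)$ and $(g,q)$ of rational maps share a horn map, then $f$ and $g$ are factors of a common rational map. If the germs also have the same number of petals, then they are conjugate.*

Thus, for rational maps with $k$ petals, any one of the $2k$ horn maps is a complete invariant of the germ. The condition on petals is necessary, as $t+t^3$ and $z(1+z)^2$, related by $z=t^2$, show.

**Theorem C.** *Let $p$ be a non-linearizable fixed point of a rational map $f$ of degree $d$.*

**(a)** *There is a rational map $H$ with a germ $(H,o)$ conjugate to $(f,p)$, with the following universal property. Every conjugacy from $(H,o)$ to a germ of a rational map $g$ has the form $R\circ H^{-n}$, where $n\ge0$ and $R$ is a rational function with $R\circ H=g\circ R$.*

**(b)** *Up to Möbius conjugacy, at most $N(d)$ pairs $(g,q)$, with $g$ a rational map, have germ conjugate to $(f,p)$. Here $N(d)$ depends only on $d$. If $f'(p)=1$, at most $(2d-2)N(d)$ pairs share a given horn map of $(f,p)$.*

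**(c)** *The group $\{f^n:n\in\mathbb Z\}$ has finite index in the centralizer of $(f,p)$ in the group of invertible germs.*

**(d)** *Suppose that*

1. *$f$ is not a composition of two rational maps;*
2. *every critical point has infinite orbit, except $\infty$ when $f$ is a polynomial;*
3. *no Möbius transformation other than the identity commutes with an iterate of $f$.*

*Then every conjugacy from $(f,p)$ to a germ of a rational map is $\mu\circ f^n$, with $\mu$ Möbius and $n\in\mathbb Z$. In particular, the centralizer of $(f,p)$ is $\{f^n:n\in\mathbb Z\}$.*

Part (c) is classical for parabolic points; the new case is that of Cremer points. Part (d) gives the optimal form of the theorem of [ACE] on quadratic germs.

**Corollary.** *For real $\alpha$, the centralizer of $e^{2\pi i\alpha}z+z^2$ at $0$ consists only of its iterates if and only if $\alpha$ is not a Brjuno number.*

The last two theorems concern a product $F=f_1\times\dots\times f_m$ of rational maps near a fixed point $p=(p_1,\dots,p_m)$. A *branch* is an irreducible germ of an analytic curve.

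**Theorem D.** *Suppose that all $p_i$ are non-linearizable. Let $V$ be an irreducible germ of an analytic set at $p$ with $F(V)=V$. After a permutation of coordinates, $V$ is the product of a point and of branches of invariant rational algebraic curves. The maps $f_i$ whose coordinates vary along the same curve are factors of a common rational map.*

This is a local analytic counterpart of the theorem of Medvedev and Scanlon [MS] on invariant algebraic varieties. It lets us return to orbits.

**Theorem E.** *Suppose that $f_i'(p_i)=1$ for all $i$. Let $z_n=(f_1^n(a_1),\dots,f_m^n(a_m))$, where each coordinate converges to $p_i$ without reaching it. There is a germ $V$ as in Theorem D, containing $z_n$ for all large $n$, such that every holomorphic germ at $p$ vanishing at infinitely many $z_n$ vanishes on $V$. In particular:*

**(a)** *If the degrees of the $f_i$ are pairwise distinct, a nonzero holomorphic germ vanishes at only finitely many $z_n$ near $p$.*

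**(b)** *If a holomorphic germ $\varphi$ at $p_1$ satisfies $\varphi(f_1^n(a_1))=f_2^n(a_2)$ for infinitely many $n$, then $\varphi\circ f_1=f_2\circ\varphi$, the germ $\varphi$ is algebraic, and $\deg f_1=\deg f_2$.*

So an arbitrarily sparse infinite sample of one parabolic orbit, taken at known times in an unknown conformal coordinate, determines the rational map up to finitely many conjugacy classes.

**Method.** We continue the graph of a conjugacy to a Riemann surface with a holomorphic self-map, and then use uniformization. This construction is Inou's [In], and Proposition 2 is close to results in [In, BE, JX]. The new point is that a non-linearizable fixed point, or the monodromy of one inverse horn map, already forces the surface to be a sphere. Theorem C also uses Pakovich's theory of semiconjugacies. Standard facts of one-variable dynamics can be found in [Mi].

## 2. Invariant leaves

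We begin with a local remark. Suppose that $P\circ T=f\circ P$, where $(T,o)$ and $(f,p)$ are invertible germs and $P$ has local degree $e\ge1$ at $o$. Then
$$f'(p)=T'(o)^e. \tag{1}$$
The germs $\tau$ with $P\circ\tau=P$ form a cyclic *deck group* of order $e$, whose elements are determined by their derivatives. Since $T\tau T^{-1}$ lies in this group, $T$ commutes with every such $\tau$.

Let $M$ be a complex manifold, and let $\mathcal B$ be the set of all branches at all points of $M$. By normalization, every branch is the image of an injective holomorphic germ $\gamma:(\mathbb C,0)\to M$. The image of any nonconstant holomorphic germ $(\mathbb C,0)\to M$ is a branch, and the germ factors holomorphically and uniquely through the corresponding $\gamma$.

For $\gamma$ injective and holomorphic on a disc, consider the map sending $t$ to the image of the germ of $\gamma$ at $t$. These maps are the inverse charts of a complex structure on $\mathcal B$. The space is Hausdorff, because distinct branches at a point meet only at that point. Its components are therefore Riemann surfaces; they are the analytic configurations of Weierstrass.

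The base-point map $\pi:\mathcal B\to M$ is holomorphic and locally injective. It has the following lifting property.

**(L)** *Every nonconstant holomorphic map $u$ from a connected Riemann surface to $M$ has exactly one holomorphic lift $\hat u$ to $\mathcal B$ with $\pi\circ\hat u=u$.*

Indeed, $\hat u(y)$ must be the image of the germ of $u$ at $y$, and this defines a holomorphic lift.

Now take $M=(\mathbb P^1)^m$ and a product $F=f_1\times\dots\times f_m$ of rational maps. Let $G:\mathcal B\to\mathcal B$ be the lift of $F\circ\pi$. It sends a branch to its image, and
$$\pi_i\circ G=f_i\circ\pi_i .$$
The fibres of $G$ are finite: the preimages of a branch $C$ are components of the curve germs $F^{-1}(C)$ at finitely many points. An *invariant leaf* is a component $X$ of $\mathcal B$ such that $G(X)\subset X$ and no $\pi_i$ is constant on $X$.

**Lemma 1.** *Let $f$ be rational or entire, with an indifferent fixed point $p$. Let $u$ be a nonconstant holomorphic map from $\{0<|z|<r\}$, $r<1$, to the domain of $f$. Suppose that $u(z^k)=f(u(z))$ for some $k\ge2$. Then $u$ omits the backward orbit of $p$.*

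*Proof.* Otherwise the functional equation gives a point $z_0$ with $u(z_0)=p$. Use a coordinate in which $p=0$, and put $w_n=u(z_0e^{2\pi i/k^n})$. Then
$$f^n(w_n)=u(z_0^{k^n})=f^n(u(z_0))=0,$$
and $0<|w_n|\le Ck^{-n}$ for large $n$.

On a small disc about $0$ we have $\frac12|w|\le|f(w)|\le\frac32|w|$. Since $(3/2)^nk^{-n}\to0$, for large $n$ the points $w_n,\dots,f^n(w_n)$ all stay in this disc and are nonzero. This is a contradiction. ∎

**Proposition 2.** *Suppose that each $f_i$ has an indifferent fixed point $p_i$. If an invariant leaf $X$ is not hyperbolic and $G|_X$ is not injective, then $X\cong\mathbb P^1$.*

*Proof.* We must exclude tori, $\mathbb C$ and $\mathbb C^*$.

On a torus, $G$ lifts to $az+b$ with $|a|^2=\deg G>1$, so all its cycles are repelling. But the nonempty finite set $\pi_1^{-1}(p_1)\cap X$ is forward invariant, so it contains a cycle. This cycle is indifferent by (1), a contradiction.

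Suppose that $X=\mathbb C$ or $\mathbb C^*$. Since $G$ has finite fibres, Picard's theorem extends it to a rational function, of degree at least 2. The set of punctures is backward invariant, so each puncture is a superattracting fixed point of $G^2$.

Apply Lemma 1 to $\pi_i$ and $f_i^2$ in a Böttcher coordinate at a puncture. The backward orbit of $p_i$ is infinite, so by Picard's theorem $\pi_i$ extends meromorphically to the puncture. Thus $\pi|_X$ extends to $\mathbb P^1$. Its lift is a holomorphic map $\mathbb P^1\to X$ equal to the identity on $X$, which is impossible. ∎

**Proposition 3.** *Suppose that all $p_i$ are indifferent fixed points. Let $o$ be an $F$-invariant branch at $p$ on which no coordinate is constant, and let $X$ be its component in $\mathcal B$. If $\pi_1(X)$ meets $J(f_1)$, in particular if $p_1$ is non-linearizable, then $X\cong\mathbb P^1$.*

*In that case $G$ and the $\pi_i$ are rational on $X$, and $o$ is a branch of the invariant rational curve $\pi(X)$.*

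*Proof.* We have $G(o)=o$, so $X$ is an invariant leaf. By (1), $|G'(o)|=1$.

Suppose that $X\not\cong\mathbb P^1$. By Proposition 2, either $X$ is hyperbolic, or $X$ is covered by $\mathbb C$ and $G$ is injective on it. In the first case $G$ is 1-Lipschitz for the hyperbolic metric. In the second case $G$ is an automorphism. It lifts to an affine map whose derivative has modulus 1, so it is an isometry of the flat metric.

In both cases, closed balls about $o$ are compact and forward invariant, and $\pi_1$ is Lipschitz on each. Hence the maps $f_1^n\circ\pi_1=\pi_1\circ G^n$ are equicontinuous at every point of $X$. Since $\pi_1$ is open, $\pi_1(X)$ lies in the Fatou set, contrary to the hypothesis. ∎

## 3. Proof of Theorem A

Apply Proposition 3 to the graph $o$ of $\varphi$, and put $P=\pi_1$ and $Q=\pi_2$ on $X\cong\mathbb P^1$. Both are local coordinates at $o$, and $Q=\varphi\circ P$ there.

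If $f,g$ are polynomials, then $P^{-1}(\infty)$ and $Q^{-1}(\infty)$ are nonempty finite sets, backward invariant under $G$. They therefore consist of exceptional points of $G$. A map with two exceptional points is conjugate to $z^{\pm d}$ and has no indifferent fixed point. So $G$ has exactly one exceptional point. Placing it at $\infty$ makes $G,P,Q$ polynomials.

Finally, suppose that $\varphi$ conjugates $(f,p)$ to a germ $(g,q)$ of an entire function. Construct $X$ and $G$ from the graph of $\varphi$ in $M=\mathbb P^1\times\mathbb C$. The surface $X$ is not compact, since it carries the nonconstant holomorphic function $\pi_2$.

The equicontinuity argument of Proposition 3 shows that $X$ is not hyperbolic. Lift $G$ to an entire function $\tilde G$ on the universal cover $\mathbb C$, fixing a point $\tilde o$ above $o$. The same argument shows that $\tilde G$ is not affine. The projections give a meromorphic function $P$ and an entire function $Q$, both nonconstant, with
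$$P\circ\tilde G=f\circ P,\qquad Q\circ\tilde G=g\circ Q.$$

Suppose that $\tilde G$ is transcendental. By [BFP, Theorem 1.1], for every $N$ there is a nonempty bounded open set $U$ each of whose points has at least $N$ preimages under $\tilde G$ in $U$, counted with multiplicity. Let $\omega$ be the spherical area form, and choose $L$ with $f^*\omega\le L\omega$. Then
$$N\int_UP^*\omega\le\int_U\tilde G^*P^*\omega=\int_UP^*f^*\omega\le L\int_UP^*\omega .$$
This is impossible for $N>L$.

So $\tilde G$ is a polynomial of degree at least 2. The backward orbit of its indifferent fixed point $\tilde o$ is infinite and bounded. Its image under $Q$ is therefore an infinite subset of the backward orbit of $q$. By Lemma 1, applied in a Böttcher coordinate, $Q$ omits this set near $\infty$. Hence $Q$ is a polynomial, and $g\circ Q=Q\circ\tilde G$ shows that $g$ is a polynomial. ∎

**Remark.** Proposition 3 also applies to Siegel points. A conjugacy between Siegel germs of rational maps is either algebraic, or has no analytic continuation to any point of the Julia set.

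## 4. Proof of Theorem B

Let $p$ be a fixed point of multiplier 1 with $k$ petals. We recall the following facts [Mi, §10].

* Each attracting direction has a basin $\mathcal A$, which is a completely invariant open subset of the Fatou set. It has a Fatou coordinate $\Phi:\mathcal A\to\mathbb C$ with $\Phi\circ f=\Phi+1$. There is a forward invariant petal $\mathcal P\subset\mathcal A$, which every orbit in $\mathcal A$ enters, and which $\Phi$ maps biholomorphically onto a right half-plane.
* Each repelling direction has a meromorphic function $\Psi$ on $\mathbb C$ with $\Psi(w+1)=f(\Psi(w))$. It maps a left half-plane biholomorphically onto a repelling petal, and $\Psi(w)\to p$ as $\operatorname{Re}w\to-\infty$. The $k$ repelling petals are disjoint and invariant under the local inverse of $f$. Every backward orbit converging nontrivially to $p$ enters one of them.

Put $\Omega=\Psi^{-1}(\mathcal A)$ and $h=\Phi\circ\Psi:\Omega\to\mathbb C$. If the two directions are adjacent, then $\Omega$ contains an upper or a lower half-plane (both if $k=1$), on which
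$$h(w)=w+\sum_{n\ge0}A_ne^{\pm2\pi inw}.$$
These $2k$ restrictions are the horn maps. Up to normalization, the transition maps of [KMRR] are these maps or their inverses.

Let $\Sigma=\Phi(\operatorname{Crit}(f)\cap\mathcal A)+\mathbb Z$, a closed discrete set. The next lemma is the covering property of horn maps, due to Epstein [Ep]. We include a proof.

**Lemma 4.** *Let $U\subset\mathbb C\setminus\Sigma$ be a round disc, and let $w_0\in\Omega$ satisfy $\zeta_0=h(w_0)\in U$. There is a holomorphic map $s:U\to\Omega$ with $h\circ s=\mathrm{id}$ and $s(\zeta_0)=w_0$.*

*Proof.* Choose $N$ with $U+N\subset\Phi(\mathcal P)$ and $\Psi(w_0+N)\in\mathcal P$. Put $\alpha(\zeta)=(\Phi|_{\mathcal P})^{-1}(\zeta+N)$. By the definition of $\Sigma$, the set $\alpha(U)$ contains no critical value of any iterate of $f$. So there are unique holomorphic maps $\beta_n:U\to\mathcal A$, $n\geq0$, with
$$f^{n+N}\circ\beta_n=\alpha,\qquad\beta_n(\zeta_0)=\Psi(w_0-n).$$
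They satisfy $f\circ\beta_{n+1}=\beta_n$ and $\Phi\circ\beta_0=\mathrm{id}$.

The $\beta_n$ omit $J(f)$, which contains $p$, and $\beta_n(\zeta_0)\to p$. By the theorems of Montel and Hurwitz, $\beta_n\to p$ locally uniformly.

For each repelling petal, the set of $\zeta$ for which $\beta_n(\zeta)$ eventually lies in that petal is therefore open. These sets partition $U$, so only the petal of $\Psi$ occurs. Using the inverse of $\Psi$ on that petal, define $s=\Psi^{-1}\circ\beta_n+n$, locally, for large $n$. This does not depend on $n$, and it satisfies $\Psi\circ s=\beta_0$ and $s(\zeta_0)=w_0$. ∎

*Proof of Theorem B.* Normalize the Fatou coordinates so that $h_f=h_g$ on a half-plane. Put $S=\Sigma_f\cup\Sigma_g$, and let $s$ be a local inverse of this common map at a point outside $S$.

By Lemma 4, applied to $f$ and to $g$, the germ $s$ continues along every path in $\mathbb C\setminus S$. By uniqueness of analytic continuation, every determination takes values in $\Omega_f\cap\Omega_g$ and is a right inverse of both $h_f$ and $h_g$.

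*Step 1: $s$ is multivalued.* Otherwise $s$ is an injective holomorphic function on $\mathbb C\setminus S$. It then extends to an injective meromorphic function on $\mathbb C$, that is, to a Möbius transformation. So $\mathbb C\setminus\Omega_f$ is countable. But this set contains $\Psi_f^{-1}(J(f))$, which is uncountable by Picard's theorem.

*Step 2: a common rational map.* Choose two determinations $s_1,s_2$ near a point $\zeta_0$, with $s_1(\zeta_0)\ne s_2(\zeta_0)$. Fix a large $N$. For $\zeta$ near $\zeta_0$, both points $\Psi_f(s_j(\zeta)+N)$ lie in $\mathcal P_f$ and have Fatou coordinate $\zeta+N$. They are therefore equal. The same holds for $g$.

Lift $(\Psi_f,\Psi_g):\mathbb C\to(\mathbb P^1)^2$ to a map $\hat\Psi:\mathbb C\to X$, where $X$ is a component of $\mathcal B$. Uniqueness in (L) gives
$$\hat\Psi(w+1)=G(\hat\Psi(w)),\qquad\hat\Psi(s_1+N)=\hat\Psi(s_2+N).$$
Thus $X$ is an invariant leaf. It is not hyperbolic, by Liouville's theorem.

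The two points $\hat\Psi(s_j(\zeta_0)-N)$ are distinct, because $\Psi_f$ is injective on a left half-plane and $N$ is large. They have the same image under $G^{2N}$. So $G|_X$ is not injective, and Proposition 2 gives $X\cong\mathbb P^1$. Both $f$ and $g$ are factors of $G|_X$.

*Step 3: conjugacy of the germs.* The cluster set of $\hat\Psi(t)$ as $t\to-\infty$ is connected, and lies in the finite set $\pi^{-1}(p,q)\cap X$. It is therefore a single point $o$, which is fixed by $G$.

Let $e_1,e_2$ be the local degrees of $\pi_1,\pi_2$ at $o$. By (1), $T=G^{e_1}$ is tangent to the identity at $o$. Let $k_f,k_g$ be the numbers of petals. In coordinates where $\pi_1(t)=t^{e_1}$, the equation $T(t)^{e_1}=f^{e_1}(t^{e_1})$ shows that $T$ has $e_1k_f$ petals. Likewise it has $e_2k_g$ petals. If $k_f=k_g$, then $e_1=e_2=:e$.

Let $\tau_j$ be the deck transformation of $\pi_j$ at $o$ with derivative $\exp(2\pi i/e)$. Both $\tau_j$ commute with $T$. The centralizer of a nontrivial germ tangent to the identity is abelian: formally, it is the product of a flow and a finite cyclic group [IY, §6]. So $\tau_1\tau_2^{-1}$ has finite order and derivative 1, and hence is the identity.

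Therefore $\pi\circ\tau_1=\pi$. Since $\pi$ is locally injective, $e=1$. Then $\pi_2\circ\pi_1^{-1}$ conjugates the germs. ∎

## 5. Proof of Theorem C

### Pakovich's theorems

A rational map is *special* if it is a Lattès map, or is conjugate to $z^{\pm d}$ or to plus or minus a Chebyshev polynomial. Special maps have no indifferent cycles.

A triple $(A,R,B)$, with $A,B$ rational maps and $A\circ R=R\circ B$, is *primitive* if $\mathbb C(R,B)=\mathbb C(z)$. Let $\nu_2^R(z)$ be the least common multiple of the local degrees of $R$ over $z$, and put $\nu_1^R(z)=\nu_2^R(R(z))/\deg_zR$. A function $\nu:\mathbb P^1\to\mathbb Z_{>0}$, equal to 1 outside a finite set, is *$A$-admissible* if
$$\nu(A(z))=\nu(z)\gcd\big(\deg_zA,\ \nu(A(z))\big)\quad\text{for all }z.$$

We use three results.

**(F1)** For a primitive triple, $\nu_2^R$ is $A$-admissible and $\nu_1^R$ is $B$-admissible [Pa1, Theorem 6.1].

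**(F2)** If $A$ is not special, there is an orbifold $(\mathbb P^1,\nu_0)$ of positive Euler characteristic such that $\nu_2^R$ divides $\nu_0$ for every primitive triple $(A,R,B)$. This combines (F1) with [Pa2, Theorem 1.2 and Lemma 6.4].

**(F3)** If $B$ is not special and has degree $d$, there are at most $N(d)$ pairs $(A_j,R_j)$ such that every solution of $A\circ R=R\circ B$ has the form
$$A=\mu\circ A_j\circ\mu^{-1},\qquad R=\mu\circ R_j\circ B^l,$$
with $\mu$ Möbius and $l\ge0$ [Pa3, Theorem 1.1].

In (F2), the monodromy of $R$ is a transitive action of the finite orbifold fundamental group of $(\mathbb P^1,\nu_0)$. So $\deg R$ is bounded in terms of $A$.

### Proof of (a)

Let $\sigma u=u\circ f$ act on the field of meromorphic germs at $p$, and let $x$ be the germ of the identity. Call a germ $t$ a *model* if it is locally injective and $\sigma t=B(t)$ for a rational map $B$. Models are exactly the conjugacies from $(f,p)$ to germs of rational maps. By Theorem A, any two models lie in $\mathbb C(t')$ for a third model $t'$.

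Let $t$ be a model with $x\in\mathbb C(t)$. The fields $K_n=\mathbb C(x,\sigma^nt)$ form a decreasing sequence between $\mathbb C(t)$ and $\mathbb C(x)$. They stabilize at a field $K(t)$, which equals $\mathbb C(s)$ for some $s$, by Lüroth's theorem.

Since $x$ and $\sigma K_n$ generate $K_{n+1}$, we have $\mathbb C(x,\sigma s)=\mathbb C(s)$. Write $x=R_0(s)$ and $\sigma s=H(s)$. Then $(f,R_0,H)$ is a primitive triple. The germ $s$ is locally injective because $x$ is, so $s$ is a model. By (F2), the degree $[K(t):\mathbb C(x)]=\deg R_0$ is bounded independently of $t$.

Choose $t$ maximizing this degree. Fix the corresponding $s$ and $H$, and put $o=s(p)$.

Let $u$ be any model, and choose a model $t'$ with $t,u\in\mathbb C(t')$. Then $K(t)\subset K(t')$, and maximality gives equality. For large $n$ it follows that
$$\sigma^nu\in\mathbb C(\sigma^nt')\subset\mathbb C(s).$$
Thus, for a rational function $R$,
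$$u=R\circ s\circ f^{-n}=R\circ H^{-n}\circ s. \tag{2}$$
If $\sigma u=g(u)$, then $R\circ H=g\circ R$. This proves (a).

### Proof of (b) and (c)

Apply (F3) to $H$. By (2), every pair $(g,q)$ with germ conjugate to $(f,p)$ is Möbius conjugate to some $(A_j,R_j(o))$. This gives the first bound.

By Theorem B, pairs sharing the given horn map have degree $d$, and those with equal numbers of petals have conjugate germs. The number of petals is at most $2d-2$, since the basin of each attracting direction contains a critical point. This gives the second bound.

If $u$ lies in the centralizer, then (2) and (F3) give
$$u=\mu\circ R_j\circ s\circ f^{l-n},\qquad f=\mu\circ A_j\circ\mu^{-1}.$$
Only finitely many Möbius transformations commute with a rational map. So there are finitely many $\mu$ for each $j$, and (c) follows.

### Proof of (d)

Let $\nu$ be $f$-admissible, and put $W=\{\nu>1\}$. Admissibility shows that $f(W)\subset W$, and that any point of $f^{-1}(W)\setminus W$ is critical. Such a point would have finite orbit and would not be fixed, contrary to hypothesis 2. So $f^{-1}(W)\subset W$, and $W$ consists of exceptional points. These are periodic and critical. Hence:

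$(*)$ *$W$ is empty, or $f$ is a polynomial and $W=\{\infty\}$.*

By (F1) and $(*)$, the function $R_0$ has at most one critical value, so it is Möbius. We may therefore take $s=x$ and $H=f$. Every model is then $R\circ f^n$, with $n\in\mathbb Z$ and $R\circ f=g\circ R$.

If $R=R_1\circ f$, then $R_1$ satisfies the same equation. So we may assume that $R\notin\mathbb C(f)$. By hypothesis 1 and Lüroth's theorem, $\mathbb C(R,f)=\mathbb C(z)$. By (F1), $\nu_1^R$ is $f$-admissible.

Suppose that $f$ is a polynomial. Comparing local degrees shows that $R(\infty)$ is a totally ramified fixed point of $g$. Its fibre under $R$ is thus backward invariant under $f$, and equals $\{\infty\}$. So $\nu_1^R(\infty)=1$.

In all cases, $(*)$ now gives $\nu_1^R\equiv1$. Thus $R$ is the universal covering of the orbifold $(\mathbb P^1,\nu_2^R)$. It is therefore the quotient map of a finite Möbius group $\Gamma$.

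For $\gamma\in\Gamma$ we have $R\circ f\circ\gamma=R\circ f$. So $f\circ\gamma=\theta(\gamma)\circ f$ for a homomorphism $\theta:\Gamma\to\Gamma$. Its kernel fixes $\mathbb C(R,f)=\mathbb C(z)$, so $\theta$ is an automorphism. If $\theta^l=\mathrm{id}$, then $\Gamma$ commutes with $f^l$. By hypothesis 3, $\Gamma$ is trivial and $R$ is Möbius. The statement about the centralizer follows from hypothesis 3 as well. ∎

### Proof of the Corollary

By the theorems of Brjuno and Yoccoz [Yo], the germ is linearizable exactly when $\alpha$ is a Brjuno number. Its centralizer is then isomorphic to $\mathbb C^*$.

Otherwise, conjugate the polynomial to $f=z^2+c$ and apply (d). Hypothesis 1 is clear. Hypothesis 2 holds because postcritically finite maps have no indifferent cycles. For hypothesis 3, a Möbius map commuting with $f^n$ fixes the unique exceptional point, so it is $az+b$. Comparing coefficients of $z^{2^n-1}$ gives $b=0$. Then $af^n(0)=f^n(0)\ne0$ gives $a=1$. ∎

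## 6. Proof of Theorem D

**Lemma 5.** *Let $(f,p)$ be a non-linearizable germ of a rational map. Let $T$ be an invertible germ of $(\mathbb C,0)$, with $P\circ T=f\circ P$ for a nonconstant germ $P:(\mathbb C,0)\to(\mathbb P^1,p)$.*

**(a)** *No nonzero meromorphic germ $\omega=a(t)\,dt^k$, $k\ge1$, satisfies $T^*\omega=c\,\omega$ with $c$ constant.*

**(b)** *If a holomorphic germ $w:(\mathbb C,0)\to\mathbb P^n$ satisfies $w\circ T=A\circ w$ for a projective automorphism $A$, then $w$ is constant.*

*Proof.* (a) The germ $T$ commutes with the deck group of $P$. The product of the pullbacks of $\omega$ under this group therefore descends to a differential of the same kind for $f$. So we may assume that $T=f$. Use a local coordinate $x$ centred at $p$.

In the parabolic case, pass to an iterate tangent to the identity. Comparing leading terms gives $c=1$. Let $\xi$ be the formal vector field with time-one map $f$. Then $\omega(\xi,\dots,\xi)$ is a nonzero $f$-invariant formal Laurent series, and hence a constant. So $\xi$ converges. Its flow makes the centralizer uncountable, contrary to Theorem C(c).

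In the Cremer case, let $z=xv(x)$, with $v(0)=1$, be the formal linearizing coordinate. The multiplier is not a root of unity, so $\omega=a_0z^j(dz/z)^k$ for some integer $j$. Put $\rho=j/k$. Then
$$\omega=a_0x^j\,y(x)^k\,(dx/x)^k,\qquad y=v^\rho\,(1+xv'/v),$$
so $y$ converges.

If $\rho=0$, then $v'/v$ converges. If $\rho\ne0$, the $n$-th coefficient of $y$ is $1+n/\rho$ times that of $v^\rho$, so $v^\rho$ converges. In both cases $v$ converges, contradicting non-linearizability.

(b) Replace $\mathbb P^n$ by the projective span of the image of $w$, which is $A$-invariant. Suppose that it has positive dimension. Triangularizing a matrix of $A$ gives independent linear forms $\ell_1,\ell_2$ such that the nonconstant meromorphic function $v=(\ell_2/\ell_1)\circ w$ satisfies $v\circ T=cv+c'$. Then $dv$ contradicts (a). ∎

*Proof of Theorem D.* Use local coordinates $x_i$ centred at $p_i$. We prove by induction on $r=\dim V$ that $V$ is a product of a point and of branches on which no coordinate is constant. This suffices: each factor is a projection of $V$, so it is invariant, and Proposition 3 applies to it.

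In proving the product decomposition we may replace $F$ by an iterate. The case $r=0$ is trivial, so let $r\ge1$.

*Step 1: an invariant flag.* We construct normal irreducible germs $V_r,\dots,V_1$, with $\dim V_j=j$. Each has an action of $F$ and an equivariant finite map to $V$.

Let $V_r$ be the normalization of $V$. Given $V_j$ with $j\ge2$, choose a coordinate $x_i$ that is not identically zero on it, and a component $E$ of $\{x_i=0\}\subset V_j$. After passing to an iterate, $E$ is invariant. Let $V_{j-1}$ be its normalization.

Call a holomorphic unit $u$ on $V_j$ *exact* if
$$u^k=c\,\frac{a\circ F}{a}$$
for some $k\ge1$, some $c\in\mathbb C^*$, and some nonzero meromorphic function $a$ on $V_j$.

Exactness passes from $V_j$ to $V_{j-1}$. To see this, let $e\ge1$ and $n$ be the orders of $x_i$ and $a$ along $E$. Then $a_1=a^ex_i^{-n}$ restricts to a nonzero meromorphic function on $E$. Since $f_i(x_i)/x_i=f_i'(0)$ on $E$, we have there
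$$u^{ke}=c^ef_i'(0)^n\,\frac{a_1\circ F}{a_1}.$$

The germ $V_1$ is smooth, and its image in $V$ is an invariant branch. Write this branch as $C\times\{0\}\subset\mathbb C^J\times\mathbb C^{J^c}$, where $J\neq\emptyset$ indexes the coordinates that are nonconstant on it.

*Step 2: $V\subset C\times\mathbb C^{J^c}$.* This is trivial if $|J|=1$. Otherwise, for distinct $i,j\in J$, let $b(x_i,x_j)$ be a reduced equation of the projection of $C$ to the $(x_i,x_j)$-plane. Invariance gives $b\circ F=ub$ for a unit $u$.

Suppose that $b$ does not vanish identically on $V$. Then $u$ is exact on $V_r$, and hence on $V_1$. Put $b_i=\partial b/\partial x_i$. This function is not identically zero on $C$, because $b$ is reduced and $x_j$ is nonconstant on $C$. Differentiating $b\circ F=ub$ gives
$$(b_i\circ F)\,f_i'(x_i)=u\,b_i\qquad\text{on }V_1.$$
So $f_i'(x_i)$ is exact on $V_1$, say $f_i'(x_i)^k=c\,(a\circ F)/a$. Then $\omega=(dx_i)^k/a$ satisfies $F^*\omega=c\,\omega$ on $V_1$, contrary to Lemma 5(a).

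Hence all these equations $b$ vanish on $V$. They define a curve germ in $\mathbb C^J$. Since $V$ is irreducible, it projects into a single branch of this curve. That branch must be $C$.

*Step 3: $V=C\times V'$.* Let $\gamma:(\mathbb C,0)\to C$ be the normalization, with coordinate $t$ and induced germ $T$. Write $y$ for the coordinates indexed by $J^c$, and $F'$ for the corresponding factor of $F$.

The map $\gamma\times\mathrm{id}$ is a finite homeomorphism onto $C\times\mathbb C^{J^c}$. So the preimage $\tilde V$ of $V$ is irreducible. It contains the $t$-axis and is invariant under $T\times F'$. Its prime ideal $I\subset\mathcal O=\mathbb C\{t,y\}$ is contained in $\mathfrak p=(y)$.

Let $\mathcal K$ be the field of meromorphic germs in $t$, and put $E_N=\mathbb C\{y\}/(y)^N$. Then
$$\mathcal O_{\mathfrak p}/\mathfrak p^N\mathcal O_{\mathfrak p}=\mathcal K\otimes_{\mathbb C}E_N.$$
The image $I_N$ of $I\mathcal O_{\mathfrak p}$ is a $\mathcal K$-subspace, of dimension $l$ say. Its Plücker coordinates define a holomorphic germ $w:(\mathbb C,0)\to\mathbb P(\Lambda^lE_N)$.

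The map $F'$ acts linearly on $E_N$, independently of $t$. The invariance of $I$ therefore gives $w\circ T=A\circ w$ for a projective automorphism $A$. By Lemma 5(b), $w$ is constant. So $I_N$ has a basis in $E_N$, and is stable under $\partial_t$.

For $b\in I$, Krull's intersection theorem now gives
$$\partial_tb\in\bigcap_N(I+\mathfrak p^N)\mathcal O_{\mathfrak p}=I\mathcal O_{\mathfrak p}.$$
Since $I$ is prime and $I\subset\mathfrak p$, it follows that $\partial_tb\in I$.

A vector of generators of $I$ therefore satisfies a homogeneous linear differential equation in $t$ with holomorphic coefficients. It vanishes at $(t,y)$ if and only if it vanishes at $(0,y)$. Thus $\tilde V=(\mathbb C,0)\times V'$ and $V=C\times V'$. The germ $V'$ is irreducible, $F'$-invariant and of dimension $r-1$, so the induction hypothesis applies to it. ∎

## 7. Proof of Theorem E

Use coordinates centred at $p$, and let $k_i$ be the number of petals of $f_i$. Each sequence $f_i^n(a_i)$ has a complete asymptotic expansion
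$$f_i^n(a_i)\sim\sum_{j\ge1}P_{ij}(\log n)\,n^{-j/k_i},$$
where the $P_{ij}$ are polynomials and $P_{i1}$ is a nonzero constant [KMRR, §4.1].

Put $k=k_1\cdots k_m$. Sending a holomorphic germ $b$ to the expansion of $b(z_n)$ is a ring homomorphism into the integral domain $\mathbb C[\log n][[n^{-1/k}]]$. Its kernel is the prime ideal
$$I=\{b:\ b(z_n)=O(n^{-M})\text{ for every }M\}.$$
This ideal is invariant under $F^{\pm1}$. So its zero set $V$ is irreducible and invariant, and Theorem D applies to it.

If $b\notin I$, then $b(z_n)$ is asymptotic to $c\,n^{-\beta}(\log n)^l$ with $c\ne0$, so it is nonzero for all large $n$. Hence every germ vanishing at infinitely many $z_n$ vanishes on $V$.

It remains to show that $z_n\in V$ for large $n$. Let $\delta_n$ be the distance, in the maximum norm, from $z_n$ to a fixed representative of $V$. The Łojasiewicz inequality, applied to generators of $I$, gives $\delta_n=O(n^{-M})$ for every $M$.

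On the closed polydisc of radius $\delta_n$ about $z_n$ we therefore have $|x_i|^{k_i}=O(1/n)$. Since $(f_i^{-1})'(x_i)=1+O(|x_i|^{k_i})$, the map $F^{-1}$ is $(1+C/n)$-Lipschitz there. It preserves $V$, so
$$\delta_{n-1}\le(1+C/n)\,\delta_n$$
for all large $n$. For fixed large $j$, this gives $\delta_j\le C_jn^C\delta_n$, which tends to $0$ as $n\to\infty$. Hence $z_j\in V$.

In particular, no coordinate is constant on $V$. If the degrees are pairwise distinct, each curve in Theorem D involves only one coordinate, so $V$ is the whole ambient germ. This proves (a).

For (b), take $m=2$. The germ $V$ has positive dimension and lies in the graph of $\varphi$, so it equals that graph. The graph is therefore invariant, and Theorem D gives the remaining assertions. ∎
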